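\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\P{\mathbb P}\def\e{\varepsilon}\def\s{\mathfrak s}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\begin{document}
\title[Approach to equilibrium for the BO equation]{On the approach to equilibrium for the Benjamin--Ono equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37K10 primary, 82C05, 60F10 secondary}
\keywords{Benjamin--Ono equation, soliton gas, Boltzmann entropy, irreversibility, recurrence times, Sutherland system}

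\begin{abstract}
Solutions of the Benjamin--Ono equation on the torus are almost periodic in time. We prove that solutions made of a large number $N$ of solitons nevertheless behave irreversibly, in the sense proposed by Boltzmann. We first compute the entropy of a macrostate, that is, the exponential rate of the Liouville volume of the $N$-solitons with a given distribution of positions and speeds. We then show that all but an exponentially small fraction of the $N$-solitons in a smooth macrostate follow a kinetic equation, relax to a homogeneous state, and stay there at every time up to $e^{cN}$. This time scale is sharp, since every $N$-soliton returns close to its initial macrostate before time $e^{CN}$. The same results hold for the classical Sutherland gas.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the long time behaviour of the Benjamin--Ono (BO) equation on the torus,
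\begin{equation}\label{BO}
\partial_t u=H\partial_x^2u-\partial_x(u^2),\qquad x\in\T:=\R/2\pi\Z .
\end{equation}
Here $u$ is real valued and $H$ is the Fourier multiplier $-i\,\mathrm{sign}(k)$. G\'erard and Kappeler \cite{GK} constructed global Birkhoff coordinates for \eqref{BO}. With Topalov \cite{GKT}, they deduced that \eqref{BO} is well-posed in $H^s$ for $s>-1/2$ and that all its solutions are almost periodic.

Almost periodicity does not say how long the almost periods are, nor what a solution does between two of them. When many modes are excited, solutions of integrable equations are observed to settle down to a statistical equilibrium \cite{Su}. The kinetic theory of soliton gases \cite{Za,El} predicts how this relaxation begins, while each soliton crosses the domain a bounded number of times. Our aim is to describe the whole time interval up to the recurrence time.

We first recall the multi-solitons of \eqref{BO}. Let $\mathcal M_N$ be the set of functions
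$$
u(x)=\sum_{j=1}^N\frac{1-|q_j|^2}{|1-q_je^{ix}|^2},\qquad 0<|q_j|<1 .
$$
It is an invariant symplectic manifold of dimension $2N$. We denote its Liouville measure by $\vol$, normalized as in Section \ref{S2}. For $u\in\mathcal M_N$, the Lax operator $L_u=-i\partial_x-T_u$ on the Hardy space, where $T_u$ is the Toeplitz operator with symbol $u$, has exactly $N$ negative eigenvalues
$$-\kappa_N<\dots<-\kappa_1<-1 .$$
Its corresponding normalized eigenfunctions $\psi_n$ satisfy $u=\sum_n|\psi_n|^2$. One may think of $|\psi_n|^2$ as the $n$th soliton and of $2\kappa_n-1$ as its speed.

Throughout the paper $K>1$ is fixed, and $\mathcal M_N^K$ is the invariant subset of $\mathcal M_N$ defined by $\kappa_N<KN$. After rescaling, the limit $N\to\infty$ is the thermodynamic limit: $N$ solitons of bounded speed on a circle of length $2\pi N$.

\begin{definition}
A macrostate is a probability measure on $\T\times[0,K]$. The macrostate of $u\in\mathcal M_N^K$ is
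$$
\mu_u:=\frac1N\sum_{n=1}^N|\psi_n(x)|^2\frac{dx}{2\pi}\otimes\delta_{\kappa_n/N}(d\xi).
$$
With $\dist$ the Wasserstein distance, we set
$$B_N(\mu,\e):=\{u\in\mathcal M_N^K:\dist(\mu_u,\mu)<\e\}.$$
\end{definition}

The $x$-marginal of $\mu_u$ is $u/N$. We identify a density $\rho$ with the measure $\rho\frac{dx}{2\pi}d\xi$.

\begin{definition}
Let
$$
\s(\rho):=\rho\log\frac{1-\rho}{\rho}+\rho\quad(0\le\rho<1),\qquad \s(\rho):=-\infty\quad(\rho\ge1).
$$
The entropy of a macrostate $\mu$ is $\mathcal S(\mu):=\int\s(\rho)$ if $\mu$ has a density $\rho$, and $\mathcal S(\mu):=-\infty$ otherwise.
\end{definition}

Our first result is Boltzmann's formula for \eqref{BO}.

\begin{theorem}\label{T1}
For every macrostate $\mu$,
$$
\lim_{\e\to0}\liminf_{N\to\infty}\frac{\log\vol B_N(\mu,\e)}N
=\lim_{\e\to0}\limsup_{N\to\infty}\frac{\log\vol B_N(\mu,\e)}N=\mathcal S(\mu).
$$
\end{theorem}

For a density $\rho_0$, let $\rho_\tau(x,\xi):=\rho_0(x-2\tau\xi,\xi)$ be the solution of the kinetic equation
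\begin{equation}\label{kin}
\partial_\tau\rho+2\xi\,\partial_x\rho=0 .
\end{equation}
As $|\tau|\to\infty$, $\rho_\tau$ converges weakly to the equilibrium $\bar\rho(\xi):=\int\rho_0\frac{dx}{2\pi}$. Write $u(t)$ for the solution of \eqref{BO} with initial data $u$. The main result is the following.

\begin{theorem}\label{T2}
Let $\rho_0\in C^\infty(\T\times[0,K])$ satisfy $0<\rho_0<1$ and $\int\rho_0=1$, and let $\delta>0$. There exist $c,\e_0>0$ such that for any $0<\e\le\e_0$ and all sufficiently large $N$,
$$
\sup_{|t|\le e^{cN}}\dist\big(\mu_{u(t)},\rho_{Nt}\big)\le\delta
$$
for all $u\in B_N(\rho_0,\e)$ outside a set of volume at most $e^{-cN}\vol B_N(\rho_0,\e)$.
\end{theorem}

The length of the time interval is optimal, up to the value of $c$.

\begin{theorem}\label{T3}
For any $\delta>0$ there exists $C>0$ with the following property. For all sufficiently large $N$ and every $u\in\mathcal M_N^K$, there is an integer $1\le t\le e^{CN}$ with $\dist(\mu_{u(t)},\mu_u)\le\delta$.
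\end{theorem}

\begin{corollary}\label{C1}
In the setting of Theorem \ref{T2}, assume that $4\delta<\dist(\rho_0,\bar\rho)$ and $\e\le\delta$. There exists $\tau_1$, independent of $N$, such that all $u\in B_N(\rho_0,\e)$ outside the exceptional set have the following properties.

$(i)$ $\dist(\mu_{u(t)},\bar\rho)\le2\delta$ for every $\tau_1/N\le|t|\le e^{cN}$.

$(ii)$ The first time $t\ge\tau_1/N$ at which $\dist(\mu_{u(t)},\mu_u)\le\delta$ lies between $e^{cN}$ and $e^{CN}$.
\end{corollary}

\begin{remark}
Since $\s$ is strictly concave, $\mathcal S(\bar\rho)>\mathcal S(\rho_0)$ in Corollary \ref{C1}. Typical solutions thus move to a set of exponentially larger volume. Not all solutions can be expected to stay there: if the $\kappa_n$ are integers, then $u(t)$ is $2\pi$-periodic in $t$.
\end{remark}

The proofs also apply to the Sutherland gas of $N$ identical particles on $\T$, with Hamiltonian
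\begin{equation}\label{Suth}
\sum_jp_j^2+\sum_{j\ne l}\frac1{4\sin^2((x_j-x_l)/2)}=\Tr A^2 .
\end{equation}
Its Lax matrix $A$ has entries $A_{jj}=p_j$ and $A_{jl}=(1-e^{i(x_j-x_l)})^{-1}$ for $j\neq l$. Let $\kappa_n$ and $v_n$ be the eigenvalues and unit eigenvectors of $A$.

\begin{theorem}\label{T4}
Theorems \ref{T1}--\ref{T3} and Corollary \ref{C1} hold for \eqref{Suth} on the set where all $\kappa_n$ lie in $(1,KN)$, with volume $dx\,dp/((2\pi)^NN!)$ and macrostate
\begin{equation}\label{macroS}
\frac1N\sum_{n,j}|v_n(j)|^2\,\delta_{(x_j,\,\kappa_n/N)} .
\end{equation}
\end{theorem}

We add some comments on what is new and on what is not proved.
\begin{itemize}
\item[1.] Equation \eqref{kin} and the macrostate \eqref{macroS} were introduced for Calogero particles by Bulchandani, Kulkarni, Moore and Cao \cite{BKMC}. Free transport also underlies the zero dispersion limit of \eqref{BO} \cite{Ga,Ge}. We claim no novelty for the validity of \eqref{kin} when $Nt$ is bounded. The point of Theorem \ref{T2} is the uniformity in time. The error in the usual commutator argument is $O(|t|)$, so that argument gives nothing beyond $t\sim1$.
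\item[2.] Results like Theorem \ref{T2} are known for the ideal gas, by Beck \cite{Be} and De Bi\`evre and Parris \cite{DP}. They rest on the independence of the particles. Here the macrostate is not a sum of one-body functions of the action-angle variables, and these variables are not independent initially. We know of no earlier result of this kind for a nonlinear PDE, or for particles interacting through a pair potential such as \eqref{Suth}.
\item[3.] Our theorems concern macroscopic observables of multi-solitons with bounded rescaled speeds. We do not prove convergence of microscopic statistics, we do not treat rough $\rho_0$ in Theorem \ref{T2}, and we do not match the constants $c$ and $C$.
\end{itemize}

\smallskip\noindent{\em Outline of proofs.}
In Section \ref{S2} we use the Birkhoff coordinates to identify $\mathcal M_N$ with an open part of the real Sutherland phase space. In Section \ref{S3} we refine the macrostate by a fast spectral variable $y$. Two explicit families of volume preserving maps act on refined macrostates as shears in the $(x,y)$ plane. They reduce the computation of the entropy to counting hard rods. In Section \ref{S4}, the refined entropy bound gives the deviation estimate for $|t|\le t_0$.

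Times $|t|\ge t_0$ are treated in Section \ref{S5}. We displace the eigenvalues in randomly chosen blocks of length $m$, so as to reverse the contribution of these blocks at time $t$. This gains a factor $e^{-cN/m}$ and costs only $e^{CN(\log m)^2/m^2}$. The main results are deduced in Section \ref{S6}.

\smallskip\noindent{\em Related work.}
The matrix pairs of Section \ref{S2} are those of Kazhdan, Kostant and Sternberg \cite{KKS}, and Lemma \ref{L1} is Ruijsenaars' duality \cite{Ru,FA}. The classical link between \eqref{BO} and Calogero--Moser systems \cite{CLP} is different from the one used here, since it involves complex particle positions. The function $\s$ is the entropy of the hard rod gas \cite{To}; see \cite{Sp} for the thermodynamics of Calogero fluids. The two-sided deformation in Section \ref{S5} is modelled on Pfister's version \cite{Pf} of the Mermin--Wagner argument. Invariant measures for \eqref{BO} are constructed in \cite{TV}, and BO soliton gases on the line are considered in \cite{PT}.

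\smallskip\noindent{\em Notation.}
We write $\langle f|g\rangle=\int f\bar g\frac{dx}{2\pi}$, and $S$ is the multiplication by $e^{ix}$ on the Hardy space $H_+$. Integrals without an indicated measure are taken with respect to $\frac{dx}{2\pi}d\xi$ or $\frac{dx}{2\pi}\frac{dy}{2\pi}d\xi$. For $N\times N$ matrices, $\tr:=N^{-1}\Tr$, $\|\cdot\|$ is the operator norm, $\|\cdot\|_1$ is the trace norm, and $|Y|_2^2:=\tr Y^*Y$.

We will use the Legendre transform
$$P(w):=\sup_{0\le\rho<1}\big(\s(\rho)-w\rho\big).$$
One has $\s''=-\rho^{-1}(1-\rho)^{-2}$, and $\s'$ maps $(0,1)$ onto $\R$. Hence the supremum is attained where $\s'(\rho)=w$, and
\begin{equation}\label{P}
P'(w)=-\rho,\qquad 0<P''(w)\le1 .
\end{equation}

\section{Multi-solitons and pairs of matrices}\label{S2}

We need the following facts from \cite[Sections 2--4, 7, 8]{GK}; see also \cite[Section 2]{GKT}.

\begin{theorem}[\cite{GK}]\label{TGK}
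Let $w\in L^2(\T,\R)$ have mean zero. The eigenvalues of $L_w$ are simple and equal $\lambda_n=n-\sum_{k>n}\gamma_k$, $n\ge0$, with $\gamma_k\ge0$. There are orthonormal eigenfunctions $f_n$ with $\langle1|f_0\rangle>0$ and $\langle f_{n+1}|Sf_n\rangle>0$. One has $S^*L_wS=L_w+1$ and
\begin{equation}\label{GKid}
(\lambda_l-\lambda_n-1)\langle f_l|Sf_n\rangle=-\langle f_l|1\rangle\langle w|Sf_n\rangle .
\end{equation}
The Birkhoff coordinates $\zeta_n=\sqrt{\gamma_n}e^{i\varphi_n}$ are positive multiples of $\langle1|f_n\rangle$. Along \eqref{BO}, the $\gamma_n$ are constant and $\dot\varphi_n=n^2-2\sum_k\min(n,k)\gamma_k$.

The function $w+N$ belongs to $\mathcal M_N$ if and only if $\gamma_N>0$ and $\gamma_n=0$ for $n>N$. On this set, $(\zeta_1,\dots,\zeta_N)$ is a symplectic diffeomorphism onto $\C^{N-1}\times\C^*$.
\end{theorem}

We normalize the Liouville measure of $\mathcal M_N$ as $\prod_{n\le N}d\gamma_n\,d\varphi_n/2\pi$.

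Call a pair $(A,U)$ of a Hermitian and a unitary $N\times N$ matrix {\em admissible} if
\begin{equation}\label{adm}
A+1-U^*AU=bb^*\quad\text{for some }b\in\C^N .
\end{equation}
Taking traces gives $|b|^2=N$. Hence, by Duhamel's formula,
\begin{equation}\label{comm}
\|[A,U]\|_1\le2N,\qquad\|[e^{irA},U]\|_1\le2N|r|,\qquad|[e^{irA},U]|_2^2\le4|r| .
\end{equation}
Let $\mathcal X_N$ be the set of $\omega=(\kappa,\theta)\in\R^N\times\T^N$ with $\kappa_{n+1}>\kappa_n+1$ for all $n<N$, with the measure $\vol=d\kappa\,d\theta/(2\pi)^N$. For $\omega\in\mathcal X_N$ define
\begin{equation}\label{AU}
A=\diag(\kappa_n),\qquad U=\diag(e^{-i\theta_n})\,O,\qquad O_{nl}=\frac{a_nb_l}{1+\kappa_l-\kappa_n},
\end{equation}
where $a_n,b_n>0$ are given by
$$
a_n^2=\prod_{j\ne n}\Big(1-\frac1{\kappa_n-\kappa_j}\Big),\qquad b_n^2=\prod_{j\ne n}\Big(1+\frac1{\kappa_n-\kappa_j}\Big).
$$
We include a proof of the next lemma to fix conventions.

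\begin{lemma}[\cite{Ru,FA}]\label{L1}
$(i)$ The matrix $O$ is orthogonal and the pair \eqref{AU} is admissible. Every admissible pair for which $A$ has spectral gaps larger than $1$ is unitarily equivalent to exactly one pair \eqref{AU}, and $\theta_n=-\arg U_{nn}$ in an eigenbasis of $A$.

$(ii)$ The admissible pairs are, up to unitary equivalence, the pairs with $U=\diag(e^{-ix_j})$ and $A$ as in \eqref{Suth}. The resulting map from $\mathcal X_N$ to the Sutherland phase space is one-to-one and symplectic, and its image has full measure.
\end{lemma}

\begin{proof}
$(i)$ Partial fractions give
$$
R(z):=\prod_j\frac{z-\kappa_j}{z-\kappa_j-1}=1+\sum_l\frac{b_l^2}{z-\kappa_l-1}.
$$
Since $R(\kappa_n)=0$, the vector $(b_l/(1+\kappa_l-\kappa_n))_l$ is an eigenvector of $A+1-bb^*$ with eigenvalue $\kappa_n$. Its squared norm is $-R'(\kappa_n)=a_n^{-2}$. So $O$ is orthogonal and \eqref{adm} holds.

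Conversely, diagonalize $A$ so that the vector in \eqref{adm} has nonnegative entries. The identity $\det(z-A-1+bb^*)=\det(z-A)$ shows that these entries are the $b_l$. The rows of $U$ then agree with those of $O$ up to phases, and $O_{nn}>0$.

$(ii)$ If $U=\diag(e^{-ix_j})$, the diagonal of \eqref{adm} says that the entries of $b$ have modulus one. We may thus take $b=\mathbf 1:=(1,\dots,1)^T$. The remaining equations say that the $x_j$ are distinct and that $A$ is as in \eqref{Suth}. The $(x_j,p_j)$ are unique up to order.

By \eqref{adm} and interlacing, $\kappa_{n+1}\ge\kappa_n+1$. Equality for some $n$ means that $\prod_{n\ne l}(\kappa_n-\kappa_l-1)=0$. For fixed $x$ this product is a polynomial in $p$, which is nonzero for widely spaced $p_j$. So equality occurs on a null set.

Locally, write the Sutherland pair as $(GAG^*,GUG^*)$, with $(A,U)$ as in \eqref{AU}, $G$ unitary and $Gb=\mathbf 1$. Put $\Xi=G^*dG$. Evaluating the form $i\Tr(A\,dU\,U^*)$ on the Sutherland pair gives
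$$
\sum p_jdx_j=i\Tr(A\,dU\,U^*)+i\Tr\big((A-U^*AU)\Xi\big)=\sum\kappa_nd\theta_n+i\,b^*\Xi b-i\Tr\Xi ,
$$
because $dO\,O^T$ has zero diagonal. Now $\Xi b=-db$, and $b$ is real of constant norm, so $b^*\Xi b=0$. Finally $\Tr\Xi=d\log\det G$ is closed.
\end{proof}

We write $U=e^{-iX}$, so that $f(X)$ is defined for functions $f$ on $\T$. For $\omega\in\mathcal X_N$, let $\mu_\omega$ be the measure \eqref{macroS}. Equivalently,
$$
\int f(x)\phi(\xi)\,d\mu_\omega=\tr\big(\phi(A/N)f(X)\big).
$$
By Lemma \ref{L1}, the flow of \eqref{Suth} is $\omega(t)=(\kappa,\theta+2t\kappa)$, that is, $U(t)=e^{-2itA}U$.

\begin{proposition}\label{P1}
The invariant set of full measure $\{\gamma_1,\dots,\gamma_N>0\}\subset\mathcal M_N$ is mapped bijectively onto $\{\kappa_1>1\}\subset\mathcal X_N$ by a volume preserving map $u\mapsto\omega$ with the following properties.

$(i)$ The flow of \eqref{BO} becomes $\theta_n\mapsto\theta_n+(2\kappa_n-1)t$.

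$(ii)$ For $k\in\Z$ and bounded $\phi$,
$$\Big|\int e^{-ikx}\phi(\xi)\,d(\mu_u-\mu_\omega)\Big|\le|k|\,\|\phi\|_\infty N^{-1/2}.$$
\end{proposition}

\begin{proof}
Let $u\in\mathcal M_N$ and $w=u-N$, so that $L_u=L_w-N$. The Blaschke product $B=\prod_j(e^{ix}-\bar q_j)/(1-q_je^{ix})$ satisfies $-iB'=uB$. Hence $L_u(Be^{inx})=nBe^{inx}$ for $n\ge0$. It follows that $E:=H_+\ominus BH_+$ is spanned by $\psi_n:=f_{N-n}$, $1\le n\le N$, and that
$$
\kappa_n=N-\lambda_{N-n}=n+\gamma_{N-n+1}+\dots+\gamma_N .
$$
The reproducing kernel of $E$ is $(1-B(z)\overline{B(z')})/(1-z\bar z')$, so $\sum|\psi_n|^2=|B'|=u$.

The space $E$ is invariant under $S^*$. Let $A=-L_u|_E$ and $M=S^*|_E$. For $f\in E$ one has $Sf-M^*f\in\C B\subset\ker L_u$. Thus $S^*L_uS=L_u+1$ implies $MAM^*=A-1$, and
$$U:=(A-1)^{-1/2}MA^{1/2}$$
is unitary. Since $1-M^*M$ is nonnegative of rank at most one,
$$U^*(A-1)U=A^{1/2}M^*MA^{1/2}=A-bb^*$$
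for some $b\in E$. So $(A,U)$ is admissible. If $\gamma_1,\dots,\gamma_N>0$, Lemma \ref{L1} provides $\omega$, and $\theta_n=-\arg\langle\psi_n|S\psi_n\rangle$.

Comparing \eqref{GKid} for $l=n$ and $l=n+1$ gives
$$
\langle f_n|Sf_n\rangle=-\gamma_{n+1}\langle f_{n+1}|Sf_n\rangle\frac{\langle f_n|1\rangle}{\langle f_{n+1}|1\rangle}.
$$
Hence $\theta_{N-n}=\pi+\varphi_n-\varphi_{n+1}$ for $0\le n<N$, with $\varphi_0=0$. The map $(\gamma,\varphi)\mapsto(\kappa,\theta)$ is therefore a volume preserving bijection.

One has $u(t,x)=w(t,x-2Nt)+N$ and $\dot\varphi_{n+1}-\dot\varphi_n=2\lambda_n+1$. A translation by $2Nt$ adds $2Nt$ to each $\theta_n$. This proves $(i)$.

For $k\ge0$, $\int e^{-ikx}\phi\,d\mu_u=\tr(\phi(A/N)M^k)$. Moreover
$$
U-M=U\big(A^{1/2}-(A-bb^*)^{1/2}\big)A^{-1/2}.
$$
The middle factor is nonnegative. Its trace is $\sum(\sqrt{\kappa_n}-\sqrt{\kappa_n-1})\le\sqrt N$, because $\kappa_n\ge n$. So $\|U-M\|_1\le\sqrt N$, and $(ii)$ follows for $k\ge0$. Conjugation gives the case $k<0$.
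\end{proof}

From now on we work on
$$\Omega_N:=\{\omega\in\mathcal X_N:\kappa_1>1,\ \kappa_N<KN\}.$$
Given $\rho_0$ as in Theorem \ref{T2}, let $V:=\s'(\rho_0)\in C^\infty(\T\times[0,K])$. We introduce the local Gibbs measure on $\Omega_N$,
\begin{equation}\label{Gibbs}
d\P_N:=Z_N^{-1}e^{-N\mathcal E(\omega)}\,d\vol,\qquad\mathcal E(\omega):=\int V\,d\mu_\omega .
\end{equation}
For an integer $k\ge0$ and $\phi\in C^1([0,K])$ with $|\phi|\le1$, set
$$
F_t(\omega):=\tr\big(\phi(A/N)U(t)^k\big),\qquad f(\tau):=\int\phi(\xi)e^{-ik(x+2\tau\xi)}\rho_0 .
$$
These are the integrals of $\phi e^{-ikx}$ against $\mu_{\omega(t)}$ and $\rho_\tau$. The key step towards Theorem \ref{T2} is the following estimate.

\begin{theorem}\label{T6}
For any $\delta>0$ there exist $c>0$ and $N_0$ such that
$$
\P_N\big(|F_t-f(Nt)|>\delta\big)\le e^{-cN}\qquad\text{for all }t\in\R,\ N\ge N_0 .
$$
\end{theorem}

Its proof has two parts, given in Sections \ref{S4} and \ref{S5}.

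\section{The entropy}\label{S3}

Fix a sequence $h=h_N>0$ with $h\to0$ and $Nh\to\infty$. We refine $\mu_\omega$ to the probability measure on $\T_x\times\T_y\times\R_\xi$
$$
\nu_\omega:=\frac1N\sum_{n,j}|v_n(j)|^2\,\delta_{(x_j,\,h\kappa_n,\,\kappa_n/N)} .
$$
Thus
\begin{equation}\label{mom}
\int\phi(\xi)e^{ijy}f(x)\,d\nu_\omega=\tr\big(\phi(A/N)e^{ijhA}f(X)\big).
\end{equation}
Let $J$ be a compact interval and $\nu$ a probability measure on $\T^2\times J$. Define $\Sigma^+_J(\nu)$ to be
$$
\lim_{\e\to0}\limsup_{N\to\infty}\frac1N\log\vol\big\{\omega\in\mathcal X_N:\dist(\nu_\omega,\nu)<\e,\ \max_n\dist(\kappa_n/N,J)<\e\big\},
$$
and define $\Sigma_J^-(\nu)$ in the same way with $\liminf$. Both functions are upper semicontinuous in $\nu$.

By a {\em shear} we mean a map of the form
$$(x,y,\xi)\mapsto(x+a(y),y,\xi)\quad\text{or}\quad(x,y,\xi)\mapsto(x,y+a(x),\xi),$$
where $a:\T\to\R$ is a bounded Borel function.

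\begin{lemma}\label{L2}
For any shear $G$, $\Sigma^\pm_J(G_*\nu)=\Sigma^\pm_J(\nu)$.
\end{lemma}

\begin{proof}
Assume first that $a$ is a trigonometric polynomial. We construct a volume preserving map $T$, defined almost everywhere on $\mathcal X_N$, which moves the $\kappa_n$ by $o(N)$ and satisfies
\begin{equation}\label{equiv}
\dist(\nu_{T\omega},G_*\nu_\omega)\to0\quad\text{uniformly for }\|A\|\le CN .
\end{equation}
It suffices to test \eqref{equiv} against $\phi(\xi)e^{ijy}e^{-ikx}$ with $\phi$ a polynomial.

For a shear of the first kind, let $T$ be $\theta_n\mapsto\theta_n+a(h\kappa_n)$, which replaces $U$ by $e^{-ia(hA)}U$. By \eqref{comm}, $\|[e^{-ia(hA)},U]\|_1=O(hN)$. Hence
$$\big\|(e^{-ia(hA)}U)^k-e^{-ika(hA)}U^k\big\|_1=O(hN),$$
and \eqref{equiv} follows from \eqref{mom}.

For a shear of the second kind, let $T$ be $p_j\mapsto p_j+h^{-1}a(x_j)$. It preserves volume by Lemma \ref{L1}. It fixes $U$ and replaces $A$ by $A'=A+h^{-1}a(X)$. One has $\|A'-A\|=O(1/h)=o(N)$ and, by \eqref{comm},
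$$
\big\|e^{ijhA'}-e^{ijhA}e^{ija(X)}\big\|_1\le\tfrac12j^2\|[hA,a(X)]\|_1=O(hN).
$$
Again \eqref{equiv} follows from \eqref{mom}.

Since $G$ is Lipschitz, \eqref{equiv} yields $\Sigma^\pm_J(G_*\nu)\ge\Sigma^\pm_J(\nu)$ for all $\nu$. By upper semicontinuity and dominated convergence, the set of $a$ for which this inequality holds is closed under bounded pointwise limits. It therefore contains all bounded Borel functions. Replacing $a$ by $-a$ gives the opposite inequality.
\end{proof}

\begin{proposition}\label{P2}
For any real $W\in C(\T^2\times[0,K])$,
$$
\limsup_{N\to\infty}\frac1N\log\int_{\Omega_N}e^{-N\int Wd\nu_\omega}\,d\vol\le\int P(W).
$$
\end{proposition}

\begin{proof}
Let $J=[0,K]$. The probability measures on $\T^2\times J$ form a compact set. By a finite covering, it suffices to show that for each of them
\begin{equation}\label{up}
\Sigma_J^+(\nu)\le\int W\,d\nu+\int P(W).
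\end{equation}

Assume first that $W$ does not depend on $x$, and extend it to a bounded, uniformly continuous function of $(y,\xi)\in\T\times\R$. Then $N\int Wd\nu_\omega=\sum_nW(h\kappa_n,\kappa_n/N)$. Cover $[-\e N,(K+\e)N]$ by consecutive intervals $I_i$ of a fixed integer length $\ell$. On $I_i$ one has $W(h\kappa,\kappa/N)=W_i+o(1)$, uniformly in $i$.

An interval $I_i$ holds at most $\ell$ points with gaps larger than $1$. The configurations of $n$ such points have volume
$$\frac{(\ell+1-n)^n}{n!}\le\exp\Big((\ell+1)\,\s\Big(\frac n{\ell+1}\Big)\Big).$$
Summing over the occupation numbers, the integral of $e^{-N\int Wd\nu_\omega}$ over the $\omega$ with all $\kappa_n$ in $[-\e N,(K+\e)N]$ is at most
$$
e^{o(N)}\prod_i(\ell+1)\,e^{(\ell+1)P(W_i)} .
$$
Since $h\to0$ and $Nh\to\infty$, the Riemann sums $\frac\ell N\sum_iP(W_i)$ converge to the integral of $P(W)$ over $\T\times[-\e,K+\e]$. Letting $\ell\to\infty$ and $\e\to0$ gives \eqref{up}.

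For general $W$ and an integer $q\ge1$, define $G(x,y,\xi)=(x',y',\xi)$ by
$$
x'=x-qy,\qquad y'=y+\{x'\}/q ,
$$
where $\{x'\}\in[0,2\pi)$ represents $x'$. This is a composition of two shears. It satisfies $qy'=x$ in $\T$ and $|y'-y|\le2\pi/q$. So $W_q(y,\xi):=W(qy,y,\xi)$ satisfies $W_q\circ G\to W$ uniformly as $q\to\infty$. By Lemma \ref{L2} and the first case,
$$
\Sigma^+_J(\nu)=\Sigma_J^+(G_*\nu)\le\int W_q\circ G\,d\nu+\int P(W_q).
$$
The curves $y\mapsto(qy,y)$ equidistribute in $\T^2$. Letting $q\to\infty$ gives \eqref{up}.
\end{proof}

\begin{proposition}\label{P3}
Let $\rho\in C(\T\times J)$ satisfy $0<\rho<1$ and $\int\rho=1$. Then the measure $\nu$ on $\T^2\times J$ with density $\rho(x,\xi)$ satisfies $\Sigma_J^-(\nu)\ge\int\s(\rho)$.
\end{proposition}

\begin{proof}
The map $(x,y)\mapsto(y,-x)$ is the composition of the shears $x\mapsto x+y$, $y\mapsto y-x$, $x\mapsto x+y$. By Lemma \ref{L2} we may replace $\nu$ by the measure $\nu^0$ with density $\rho(y,\xi)$.

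Choose $\ell=\ell_N\to\infty$ with $\ell h\to0$, and fill $NJ$ with consecutive intervals $I_i$ of length $\ell$. Let $\rho_i$ be the value of $\rho(h\kappa,\kappa/N)$ at the left end of $I_i$. Then $\sum\ell\rho_i=N+o(N)$. We can therefore choose integers $n_i=\ell(\rho_i+o(1))$, uniformly in $i$, with sum $N$.

Put $n_i$ points in $I_i$, with gaps larger than $1$ and at distance larger than $1/2$ from its ends. By Stirling's formula, these configurations $\kappa$ have volume
$$
\prod_i\frac{(\ell-n_i)^{n_i}}{n_i!}=\exp\Big(N\int\s(\rho)+o(N)\Big).
$$
For all of them, the $(y,\xi)$-marginal of $\nu_\omega$ is $o(1)$-close to that of $\nu^0$.

Now fix $\kappa$ and let $\theta$ be uniformly distributed. For $k\ne0$ consider $Q(\theta)=\tr(\phi(A/N)e^{ijhA}U^k)$. Adding $\alpha$ to all $\theta_n$ multiplies $Q$ by $e^{-ik\alpha}$, so $Q$ has mean zero. Since $\partial_{\theta_n}U$ has rank one and norm one, $|\partial_{\theta_n}Q|\le|k|\|\phi\|_\infty/N$. By Poincar\'e's inequality on $\T^N$, the variance of $Q$ is $O(1/N)$. Hence $\dist(\nu_\omega,\nu^0)\to0$ in probability, uniformly in $\kappa$.
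\end{proof}

\begin{corollary}\label{C2}
The formula of Theorem \ref{T1} holds for the sets $\{\omega\in\Omega_N:\dist(\mu_\omega,\mu)<\e\}$.
\end{corollary}

\begin{proof}
Take $h=N^{-1/2}$. By Proposition \ref{P2} and Markov's inequality, the upper limit is at most $\int Wd\mu+\int P(W)$ for any continuous $W(x,\xi)$. This bound extends to bounded Borel $W$ by bounded pointwise limits.

If $\mu$ charges a null set, let $W$ be a large negative multiple of its indicator. This gives the bound $-\infty$. If $\mu$ has density $\rho$, let $W$ be $\s'(\rho)$ truncated at $\pm r$, with $\s'(0)=+\infty$ and $\s'=-\infty$ on $[1,\infty)$. As $r\to\infty$, $W\rho+P(W)$ decreases to $\s(\rho)$. This proves the upper bound.

For the lower bound, assume that $\mathcal S(\rho)>-\infty$. Replacing $\rho$ by $(1-\eta)\rho+\eta/K$ with $\eta$ small, and using concavity, we may assume that $\rho$ takes values in a compact subset of $(0,1)$. Then $\rho$ is the limit, in $L^1$ and in entropy, of densities as in Proposition \ref{P3} with $J\subset(0,K)$. For such $J$, small $\e$ and large $N$, the configurations counted by $\Sigma_J^-$ belong to $\Omega_N$.
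\end{proof}

\section{The deviation estimate. Part 1}\label{S4}

\begin{proposition}\label{P4}
For any $\delta>0$ there exists $t_0>0$ such that the estimate of Theorem \ref{T6} holds for $|t|\le t_0$. For $k=0$ it holds for all $t$.
\end{proposition}

\begin{proof}
By Corollary \ref{C2} and the choice of $V$,
$$
\liminf\frac1N\log Z_N\ge\int\big(\s(\rho_0)-V\rho_0\big)=\int P(V).
$$
Let $h$ be any sequence as in Section \ref{S3}, and let $Q\in C(\T^2\times[0,K])$ be real with $|Q|\le1$. Proposition \ref{P2} and \eqref{P} give, for $r\in\R$,
$$
\limsup\frac1N\log\int e^{Nr\int Qd\nu_\omega}d\P_N\le\int\big(P(V-rQ)-P(V)\big)\le r\int Q\rho_0+\frac{Kr^2}2 .
$$
We apply Markov's inequality with $r=\pm\delta/4K$ to real and imaginary parts. For complex $Q$ with $|Q|\le1$ we obtain
\begin{equation}\label{LD}
\limsup\frac1N\log\P_N\Big(\Big|\int Q\,d\nu_\omega-\int Q\rho_0\Big|>\frac\delta2\Big)\le-\frac{\delta^2}{32K}.
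\end{equation}
The right-hand side depends neither on $Q$ nor on $h$. If $k=0$, then $F_t$ and $f$ are constant in time, and \eqref{LD} is the claim.

Let $k\ge1$ and $c=\delta^2/64K$. By \eqref{comm},
\begin{align}
F_t&=\tr\big(\phi(A/N)e^{-2iktA}U^k\big)+O(|t|)\nonumber\\
&=\int\phi(\xi)e^{-ik(x+2Nt\xi)}d\mu_\omega+O(|t|).\label{free}
\end{align}
Suppose that no pair $(t_0,N_0)$ works with this $c$. Then the estimate fails along sequences $N_j\uparrow\infty$ and $t_j\to0$. We may assume that $N_jt_j\to\tau\in[-\infty,\infty]$.

If $\tau$ is finite, \eqref{free} contradicts \eqref{LD} with $Q=\phi e^{-ik(x+2\tau\xi)}$.

If $\tau=\pm\infty$, choose $h_{N_j}=2|t_j|$, and $h_N=N^{-1/2}$ for the other values of $N$. The integral in \eqref{free} equals $\int Qd\nu_\omega$ with $Q=\phi e^{-ik(x\pm y)}$. Now $\int Q\rho_0=0$, since $\rho_0$ does not depend on $y$. Also $f(N_jt_j)\to0$ by the Riemann--Lebesgue lemma. This again contradicts \eqref{LD}.
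\end{proof}

\section{The deviation estimate. Part 2}\label{S5}

\begin{proposition}\label{P5}
Let $k\ge1$ and $\delta,t_0>0$. There exist $c>0$ and $N_0$ such that $\P_N(|F_t|>\delta)\le e^{-cN}$ for all $|t|\ge t_0$ and $N\ge N_0$.
\end{proposition}

We need some preparation. In the variables $z_n:=\kappa_n-n$, the set $\Omega_N$ is given by
$$0<z_1<\dots<z_N<(K-1)N .$$
We will choose a small $\beta>0$ and a large $\Lambda$, then a large $m$, and finally $N_0\ge m^2$. Constants $C$ may depend on $k,\phi,V,K,t_0,\beta$. They do not depend on $m$, $N$, $t$, $\omega$, or on the vector $\sigma$ introduced below.

The {\em blocks} are the intervals $I_j=[jm,(j+1)m)$, $0\le j<\lfloor(K-1)N/m\rfloor$. The {\em core} of $I_j$ is $[(j+\beta)m,(j+1-\beta)m]$. A block is {\em light} if it contains at most $\Lambda m$ of the $z_n$. An index $n$ is {\em regular} if $z_n$ lies in the core of a light block.

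\begin{lemma}\label{L3}
There exist $\beta$ and $\Lambda$, independent of $m\ge1$, such that for large $N$ the probability of having more than $\delta N/8$ irregular indices is at most $e^{-N}$.
\end{lemma}

\begin{proof}
Under the normalized volume of $\Omega_N$, the $z_n$ are the ordered values of $N$ independent uniform points. The density of $\P_N$ with respect to this law is at most $e^{2N\|V\|_\infty}$.

At most $N/(\Lambda m)$ blocks are not light. So for large $N$ the irregular points lie in one of at most $2^{KN}$ fixed sets, each of relative length at most
$$\eta:=3\beta+\frac1{\Lambda(K-1)}.$$
More than $\delta N/8$ points fall into a given one of these sets with probability at most $2^N\eta^{\delta N/8}$. It suffices to choose $\eta<1$ so small that $2^{K+1}e^{2\|V\|_\infty}\eta^{\delta/8}\le e^{-1}$.
\end{proof}

Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[\beta,1-\beta]$. For a vector $\sigma=(\sigma_j)$ of zeros and ones, indexed by the blocks, put
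$$
g(z):=\frac{\pi}{2kt}\sum_j\sigma_j\,\chi\Big(\frac zm-j\Big).
$$
Since $|t|\ge t_0$, one has $|g|\le C$ and $|g'|\le C/m\le1/2$ for large $m$. For $|r|\le1$ define
$$
T_\sigma^r:\ z_n\mapsto z_n+rg(z_n),\qquad\theta_n\mapsto\theta_n .
$$
This is a diffeomorphism of $\Omega_N$ which keeps each point in its block. Let $O(r)$ be the matrix \eqref{AU} at $T^r_\sigma\omega$.

\begin{lemma}\label{L4}
For $|r|\le1$,
$$|\partial_rO(r)|_2\le C\frac{\log m}m,\qquad|\partial_r^2O(r)|_2\le C\frac{(\log m)^2}{m^2}.$$
\end{lemma}

\begin{proof}
For $n\ne j$ let $\Delta=\Delta_{nj}:=\kappa_n(r)-\kappa_j(r)$. It is affine in $r$, with $\dot\Delta=g(z_n)-g(z_j)$. One has
$$
|\Delta|\ge|n-j|+\tfrac12|z_n-z_j|,\qquad|\dot\Delta|\le C\min\Big(1,\frac{|z_n-z_j|}m\Big).
$$
Therefore
\begin{equation}\label{strain}
\frac{|\dot\Delta|}{|\Delta|-1}\le C\min\Big(\frac1m,\frac1{|n-j|}\Big).
\end{equation}
The first and second derivatives of $\log(1\pm1/\Delta)$ in $\Delta$ are bounded by $|\Delta|^{-1}(|\Delta|-1)^{-1}$ and $2|\Delta|^{-1}(|\Delta|-1)^{-2}$. Hence, for $i=1,2$,
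$$
|\partial_r^i\log a_n|+|\partial_r^i\log b_n|\le C\sum_{j\ne n}\frac1{|n-j|}\min\Big(\frac1m,\frac1{|n-j|}\Big)^i\le C\frac{\log m}{m^i}.
$$
By \eqref{strain}, $|\partial^i_r\log|1-\Delta_{nl}||\le C/m^i$ as well. It follows from \eqref{AU} that
$$|\partial_r^iO_{nl}|\le C\Big(\frac{\log m}m\Big)^i|O_{nl}| .$$
Since $|O|_2=1$, the lemma follows.
\end{proof}

The next lemma bounds the cost of the deformation.

\begin{lemma}\label{L5}
For any measurable $E\subset\Omega_N$,
$$
\P_N(E)\le e^{CN(\log m)^2/m^2}\cdot\tfrac12\big(\P_N(T^1_\sigma E)+\P_N(T_\sigma^{-1}E)\big).
$$
\end{lemma}

\begin{proof}
Write $V=\sum_jV_j(\xi)e^{-ijx}$, so that $\mathcal E=\sum_j\tr(V_j(A/N)U^j)$. Along $T^r_\sigma\omega$ we may freeze the factors $V_j(A/N)$, with a total error $C/N$. For a fixed matrix $Y$, H\"older's inequality gives
$$
|\partial_r^2\tr(YU^j)|\le\|Y\|\big(|j|\,|\partial_r^2O|_2+j^2|\partial_rO|_2^2\big).
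$$
As $V$ is smooth and $N\ge m^2$, Lemma \ref{L4} yields
$$
\mathcal E(T_\sigma^1\omega)+\mathcal E(T_\sigma^{-1}\omega)-2\mathcal E(\omega)\le C\frac{(\log m)^2}{m^2}.
$$
The Jacobians $\mathcal J_\pm$ of $T_\sigma^{\pm1}$ satisfy
$$\mathcal J_+\mathcal J_-=\prod_n\big(1-g'(z_n)^2\big)\ge e^{-CN/m^2}.$$
So the density $\varpi$ of $\P_N$ satisfies
$$
\varpi(\omega)\le e^{CN(\log m)^2/m^2}\big(\varpi(T_\sigma^1\omega)\mathcal J_+\cdot\varpi(T_\sigma^{-1}\omega)\mathcal J_-\big)^{1/2}.
$$
Bound the geometric mean by the arithmetic mean and integrate over $E$.
\end{proof}

\noindent{\em Proof of Proposition \ref{P5}.}
Let $E$ be the set of $\omega$ with $|F_t(\omega)|>\delta$ and at most $\delta N/8$ irregular indices. By Lemma \ref{L3} it suffices to bound $\P_N(E)$. Define
$$
w_j(\omega):=\frac1N\sum_{z_n\in I_j}\phi(\kappa_n/N)\,\big(U(t)^k\big)_{nn}
$$
if $I_j$ is light, and $w_j(\omega):=0$ otherwise. These functions do not depend on $\sigma$. They satisfy $|w_j|\le\Lambda m/N$ and $\sum|w_j|\le1$, so that
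\begin{equation}\label{wsum}
\sum_j|w_j|^2\le\frac{\Lambda m}N .
\end{equation}
We claim that for large $m$ and every $\sigma$,
\begin{equation}\label{incl}
T_\sigma^{\pm1}E\subset E_\sigma:=\Big\{\omega':\Big|\sum_j(-1)^{\sigma_j}w_j(\omega')\Big|\ge\frac\delta2\Big\}.
\end{equation}

Let $\omega\in E$ and $\omega'=T_\sigma^{\pm1}\omega$, and mark the matrices of $\omega'$ with a prime. Put $R:=\diag(e^{\pm2itg(z_n)})$. Then
$$RU'(t)=\diag(e^{-i\theta_n-2it\kappa_n})\,O',$$
so by Lemma \ref{L4}
$$|U(t)-RU'(t)|_2=|O-O'|_2\le C\frac{\log m}m .$$
The function $tg$ does not depend on $t$, and $|z_n-z_l|\le|\kappa_n-\kappa_l|$. Hence
$$
|R_{nn}-R_{ll}|^2\le C\min\Big(1,\frac{|\kappa_n-\kappa_l|^2}{m^2}\Big)\le Cm\int_0^{1/m}|e^{ir\kappa_n}-e^{ir\kappa_l}|^2dr .
$$
Multiplying by $O_{nl}^2/N$, summing, and using \eqref{comm}, we get $|[R,O]|_2^2\le C/m$. Consequently $|[R,U'(t)]|_2=|[R,O']|_2\le Cm^{-1/2}$, and
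$$
|U(t)^k-R^kU'(t)^k|_2\le Cm^{-1/2}.
$$
If $n$ is regular for $\omega$ and $z_n\in I_j$, then $R_{nn}^k=(-1)^{\sigma_j}$. The configurations $\omega$ and $\omega'$ have the same indices in each block, and $|\kappa_n'-\kappa_n|\le C$. Therefore
$$
\Big|F_t(\omega)-\sum_j(-1)^{\sigma_j}w_j(\omega')\Big|\le2\cdot\frac\delta8+\frac C{\sqrt m}+\frac CN\le\frac\delta2
$$
for large $m$. This proves \eqref{incl}.

Now let $\sigma$ be uniformly distributed. For each fixed $\omega'$, Hoeffding's inequality for the real and imaginary parts, together with \eqref{wsum}, shows that $\omega'\in E_\sigma$ with probability at most $4\exp(-\delta^2N/16\Lambda m)$. Lemma \ref{L5} and \eqref{incl} give $\P_N(E)\le e^{CN(\log m)^2/m^2}\P_N(E_\sigma)$ for every $\sigma$. Averaging over $\sigma$, we obtain
$$
\P_N(E)\le4\exp\Big(N\Big(C\frac{(\log m)^2}{m^2}-\frac{\delta^2}{16\Lambda m}\Big)\Big).
$$
Since $C$ and $\Lambda$ are independent of $m$, the exponent is negative for a large fixed $m$. None of the choices depends on $t$. \hfill$\square$

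\medskip\noindent{\em Proof of Theorem \ref{T6}.}
Let $t_0$ be given by Proposition \ref{P4}. It remains to treat $k\ge1$ and $|t|\ge t_0$. For large $N$ one then has $|f(Nt)|\le\delta/2$ by the Riemann--Lebesgue lemma. Apply Proposition \ref{P5} with $\delta/2$. \hfill$\square$

\section{Proofs of the main results}\label{S6}

We prove the statements for \eqref{BO} and for \eqref{Suth} together, which also gives Theorem \ref{T4}. We use repeatedly the following consequence of compactness. For any $\delta>0$ there are $\delta'>0$ and finitely many test functions $\phi(\xi)e^{-ikx}$ as in Theorem \ref{T6} with this property: two macrostates whose integrals of these functions differ by at most $\delta'$ are at distance at most $\delta$. In particular, Proposition \ref{P1} gives
\begin{equation}\label{close}
\dist(\mu_u,\mu_\omega)\to0\quad\text{as }N\to\infty,\ \text{uniformly on }\Omega_N .
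\end{equation}

\smallskip\noindent{\em Proof of Theorem \ref{T1}.}
Combine Corollary \ref{C2} with Lemma \ref{L1} for \eqref{Suth}, and with Proposition \ref{P1} and \eqref{close} for \eqref{BO}. \hfill$\square$

\medskip\noindent{\em Proof of Theorem \ref{T2}.}
The functions $t\mapsto F_t(\omega)$ and $t\mapsto f(Nt)$ are Lipschitz with constant $2kKN$. We apply Theorem \ref{T6} to finitely many test functions and to all times in a grid of mesh $\eta/N$, with $\eta$ small. The grid has $O(Ne^{cN})$ points in $[-e^{cN},e^{cN}]$. So for small $c>0$ and large $N$, the set
$$
D_N:=\Big\{\omega\in\Omega_N:\sup_{|t|\le e^{cN}}\dist(\mu_{\omega(t)},\rho_{Nt})>\frac\delta2\Big\}
$$
satisfies $\P_N(D_N)\le e^{-3cN}$.

Choose $\e_0$ such that $|\int Vd\mu-\int V\rho_0|\le c/2$ whenever $\dist(\mu,\rho_0)\le2\e_0$. Let $\e\le\e_0$, and view $B=B_N(\rho_0,\e)$ as a subset of $\Omega_N$. By \eqref{close}, for large $N$ the density of $\P_N$ varies on $B$ by a factor at most $e^{cN}$. By \eqref{close} and Theorem \ref{T6} at $t=0$, $\P_N(B)\ge1/2$ for large $N$. Hence
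$$
\frac{\vol(D_N\cap B)}{\vol B}\le e^{cN}\,\frac{\P_N(D_N)}{\P_N(B)}\le2e^{-2cN}\le e^{-cN}.
$$
This proves the theorem for \eqref{Suth}.

By Proposition \ref{P1} and \eqref{close}, $\mu_{u(t)}$ is, up to a uniform error $o(1)$, the translate of $\mu_{\omega(t)}$ by $-t$ in $x$. This translation moves $\rho_{Nt}$ by $o(1)$, uniformly in $t$. Indeed, the translation is small for $|t|\le N^{-1/2}$, and for $|t|\ge N^{-1/2}$ the measure $\rho_{Nt}$ is close to the translation invariant $\bar\rho$. The theorem for \eqref{BO} follows. \hfill$\square$

\medskip\noindent{\em Proof of Theorem \ref{T3}.}
Let $q$ be a positive integer. By Dirichlet's box principle, there is an integer $1\le t\le q^N$ at which every $\theta_n$ is within $2\pi/q$ of its initial value. The matrix $U$ has then changed by at most $2\pi/q$ in norm. So the integral of $\phi e^{-ikx}$ against $\mu_\omega$ has changed by at most $2\pi k/q$. Choose $q$ large in terms of $\delta$, and use \eqref{close}. This proves the claim with $C=\log q$ on the dense set parametrized by $\Omega_N$. It extends to all data by continuity, since only finitely many times $t$ are involved. \hfill$\square$

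\medskip\noindent{\em Proof of Corollary \ref{C1}.}
Choose $\tau_1$ with $\dist(\rho_\tau,\bar\rho)\le\delta$ for $|\tau|\ge\tau_1$. Then $(i)$ follows from Theorem \ref{T2}. For the times in $(i)$,
$$\dist(\mu_{u(t)},\mu_u)\ge\dist(\rho_0,\bar\rho)-2\delta-\e>\delta .$$
This is the lower bound in $(ii)$. The upper bound is Theorem \ref{T3}, since $\tau_1/N\le1$ for large $N$. \hfill$\square$

\end{document}
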